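\documentclass[11pt]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ehk}{e_{\rm HK}}
\newcommand{\m}{\mathfrak m}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Every real number at least one is a Hilbert--Kunz multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real numbers occur as Hilbert--Kunz multiplicities and which occur as $F$-signatures. For every prime $p$, every real number $\alpha\geq1$ is the Hilbert--Kunz multiplicity of a strongly $F$-regular hypersurface $\FF_p[[x_1,\dots,x_n]]/(F)$, and every real number in $[0,1]$ is the $F$-signature of a hypersurface. The Hilbert--Kunz multiplicities of six-dimensional hypersurfaces already contain a half-line. For hypersurfaces defined by polynomials over $\FF_p$, the values of both invariants are dense in an interval in a fixed dimension.
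\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring of dimension $d$ and characteristic $p>0$. Its Hilbert--Kunz multiplicity
\[
\ehk(R)=\lim_{e\to\infty}p^{-ed}\operatorname{length}\bigl(R/\m^{[p^e]}\bigr)
\]
exists by Monsky \cite{Mon83} and lies in $[1,\infty)$. If $R$ is $F$-finite, its $F$-signature $s(R)$ is the asymptotic proportion of free summands in $F^e_*R$. It exists by Tucker \cite{Tuc12} and lies in $[0,1]$. See \cite{Hun13} for a survey. Das, Landsittel and Pham \cite{DLP} open their paper with the basic question: \emph{which real numbers occur as Hilbert--Kunz multiplicities?}

\subsection*{Previous results}
Monsky proposed an irrational example \cite{Mon08}, and showed that a conjecture on a nodal cubic in characteristic two would give transcendental values \cite{Mon09}. Brenner \cite{Bre13} proved that irrational values occur. Das, Landsittel and Pham \cite{DLP} proved that the Hilbert--Kunz multiplicity of an $\m$-primary ideal can be transcendental, over any uncountable algebraically closed field of odd characteristic. Truong \cite{Tru} then proved Monsky's conjecture, and obtained an explicit seven-dimensional hypersurface over $\FF_2$ whose Hilbert--Kunz multiplicity and $F$-signature are transcendental. These constructions give countably many values. We know of no earlier proof that either invariant takes uncountably many values.

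\subsection*{New results}
We answer the question completely, for both invariants and in every positive characteristic. A \emph{hypersurface} will mean a ring $\FF_p[[x_1,\dots,x_n]]/(F)$ with $0\neq F\in(x_1,\dots,x_n)$. We write $\ehk(F)$ and $s(F)$ for its invariants. Its multiplicity is the order of $F$.

\begin{mainthm}\label{thmA}
Let $p$ be any prime.
\begin{enumerate}
\item Every real number $\alpha\geq1$ is the Hilbert--Kunz multiplicity of a strongly $F$-regular hypersurface over $\FF_p$.
\item Every real number in $[0,1]$ is the $F$-signature of a hypersurface over $\FF_p$.
\end{enumerate}
\end{mainthm}

In particular, the rings in (1) are normal Gorenstein domains. We can also prescribe the multiplicity and bound the dimension.

\begin{mainthm}\label{thmB}
Let $p$ be a prime, $D\geq2$ an integer, and $I\subset(1,D)$ a compact interval. There is an integer $n$ such that, for every $\alpha\in I$, some $F\in\FF_p[[x_1,\dots,x_n]]$ of order $D$ defines a strongly $F$-regular hypersurface with $\ehk(F)=\alpha$. If $D=2$, then moreover $s(F)=2-\alpha$.
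\end{mainthm}

Theorem~\ref{thmA} follows, since $\ehk(x_1)=s(x_1)=1$ and $s(x_1^2)=0$. A hypersurface of multiplicity $D\geq2$ satisfies $1<\ehk\leq D$ (see \cite{WY00,Hun13}), and $\ehk(x_1^D)=D$. Thus the Hilbert--Kunz multiplicities of such hypersurfaces form exactly the interval $(1,D]$.

Large values all occur in one dimension, which does not depend on $p$.

\begin{mainthm}\label{thmC}
For every prime $p$, every sufficiently large real number is the Hilbert--Kunz multiplicity of a six-dimensional hypersurface over $\FF_p$.
\end{mainthm}

There are also consequences for algebraic singularities.

\begin{mainthm}\label{thmD}
Let $p$ be any prime.
\begin{enumerate}
\item In Theorem~\ref{thmB} one can choose $n$ so that every $\alpha\in I$ is a limit of numbers $\ehk(F)$, where the $F\in\FF_p[x_1,\dots,x_n]$ are polynomials of order $D$ defining strongly $F$-regular hypersurfaces. If $D=2$, their $F$-signatures tend to $2-\alpha$.
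\item The $F$-signatures of nine-dimensional hypersurfaces defined by polynomials over $\FF_p$ satisfy neither the ascending nor the descending chain condition.
\end{enumerate}
\end{mainthm}

An ascending chain of $F$-signatures in characteristic two and dimension four was proposed in \cite{ASS}, conditionally on a conjecture. A companion manuscript on that family is announced in \cite{Tru}.

Two features of Theorem~\ref{thmA} are unavoidable. First, the dimension must grow as $\alpha\to1$, because in a fixed dimension there is a gap above $1$ \cite{AE08}. Second, local rings essentially of finite type over fields have only countably many Hilbert--Kunz multiplicities. Indeed, such a ring $R$ and its maximal ideal are defined over a finitely generated subfield. This gives a flat local map $R_0\to R$ with $\m_0R=\m$, so that $\ehk(R)=\ehk(R_0)$, and there are only countably many $R_0$. We do not determine this countable set.

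\subsection*{Method}
In Section~\ref{sec:digits} we construct a power series in five variables whose Hilbert--Kunz function records the digits of a $p$-adic integer. The digits appear only in a bounded term, so they do not affect its Hilbert--Kunz multiplicity. In Section~\ref{sec:transfer} we move them into the leading term, by proving that
\begin{equation}\label{eq:series}
\ehk\bigl(f+x^{p+1}-y^{p+1}\bigr)
=(p^2-1)\sum_{e\geq1}\frac{\dim A/(\m^{[p^e]},f)}{p^{(d+1)e}}
\end{equation}
for every $f$ in the maximal ideal of $A=\FF_p[[x_1,\dots,x_d]]$. This gives Theorem~\ref{thmC}. Section~\ref{sec:AS} computes the Hilbert--Kunz multiplicity of $z^r-hz+H$, where $r$ is a power of $p$ and $H$ is arbitrary. In Section~\ref{sec:monomials} we choose $H$ so that this number is just above a given target. In Section~\ref{sec:proof} we choose $h$, using the digits, so that it equals the target.

We work with the Jordan block formalism of Han and Monsky \cite{HM93} and the normalized colengths of Monsky and Teixeira \cite{MT06}. The idea of adding equations in new variables, so that special values of generating series become Hilbert--Kunz multiplicities, is due to Monsky in characteristic two \cite{Mon08,Mon09}. The pairing \eqref{eq:pairing} is a finite version of the integrals used by Meng \cite{Meng}. Apart from the standard facts recalled in Section~\ref{sec:prelim}, the proofs are self-contained.

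\section{Ranks and Jordan blocks}\label{sec:prelim}

Throughout, $k=\FF_p$, dimensions of vector spaces are taken over $k$, the letter $q$ denotes a power of $p$, and $x_+=\max(x,0)$.

Let $A=k[[x_1,\dots,x_d]]$ have maximal ideal $\m$, and let $g\in\m$. We write $V_q(g)$ for $A/\m^{[q]}$, regarded as a $k[T]$-module on which $T$ acts as $g$. It is killed by $T^q$. Define the normalized rank
\[
\rho_q(g)=q^{-d}\dim\bigl(g\cdot A/\m^{[q]}\bigr)\in[0,1].
\]
It does not change when unused variables are added. Flatness of Frobenius and multiplicativity of rank under tensor products give
\begin{equation}\label{eq:rho}
\rho_{pq}(g^p)=\rho_q(g),\qquad
\rho_q(gg')=\rho_q(g)\rho_q(g')\quad\text{if $g,g'$ have disjoint variables.}
\end{equation}

We use the following standard facts, for $0\neq F\in\m$.
\begin{enumerate}
\item[(F1)] $\ehk(F)=\lim_q q(1-\rho_q(F))$ and $s(F)=\lim_q q\rho_q(F^{q-1})$. The first formula is the definition. The second holds because, by Fedder's lemma, the splitting numbers of $A/(F)$ are the lengths of $A/(\m^{[q]}:F^{q-1})$; see \cite{Fed83,BST13}.
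\item[(F2)] $\ehk(FF')=\ehk(F)+\ehk(F')$ for $0\neq F'\in\m$. This is additivity of Hilbert--Kunz multiplicity \cite{Mon83} on the sequence $0\to A/(F)\to A/(FF')\to A/(F')\to0$.
\item[(F3)] If $s(F)>0$, then $A/(F)$ is strongly $F$-regular \cite{AL03}.
\item[(F4)] If $F=uv+F'$, where $F'$ does not involve the variables $u,v$, then $s(F)=2-\ehk(F)$. Indeed, for a parameter ideal $J$ of a Gorenstein ring with socle representative $\xi$, one has $s=\ehk(J)-\ehk(J+(\xi))$ \cite[Theorem~11]{HL02}. Take $J$ generated by $u-v$ and the remaining variables. It has colength $2$, and $J+(u)$ is the maximal ideal.
\end{enumerate}

By a \emph{module} we mean a finite-dimensional $k[T]$-module on which $T$ is nilpotent. Every module is a direct sum of \emph{blocks} $J_a=k[T]/(T^a)$, with uniquely determined multiplicities. Let $n_a(g,q)$ be the multiplicity of $J_a$ in $V_q(g)$. We let $T$ act on a tensor product as $T\otimes1+1\otimes T$. Then $V_q(G+H)=V_q(G)\otimes V_q(H)$ if $G,H$ have disjoint variables, and
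\begin{equation}\label{eq:coker}
(N\otimes J_a)/T(N\otimes J_a)\cong N/T^aN.
\end{equation}

Let $N$ be a module and let $G\in k[T][z]$ be monic of degree $r$ in $z$. Division with remainder gives the following facts, which we use without comment. The quotient $N[z]/(G^a)$ has dimension $ra\dim N$. Its submodule $G^c\cdot N[z]/(G^a)$ is isomorphic to $N[z]/(G^{(a-c)_+})$. If $N'\subseteq N$ is a submodule, then $N'[z]/(G^a)$ embeds in $N[z]/(G^a)$.

For $H\in\m$ and a real function $\varphi$ on $[0,1]$, put
\begin{equation}\label{eq:pairing}
\langle H,\varphi\rangle_q=\frac{q}{\dim V_q(H)}\sum_{a=1}^q n_a(H,q)\,\varphi(a/q).
\end{equation}
In particular, $\langle H,1\rangle_q=q(1-\rho_q(H))$. For a power $q_0$ of $p$, say that $\varphi$ has \emph{level} $q_0$ if $\varphi(0)=0$ and $\varphi$ is affine on each interval $[c/q_0,(c+1)/q_0]$ with $c$ an integer.

\begin{lemma}\label{lem:stable}
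If $\varphi$ has level $q_0$, then $\langle H,\varphi\rangle_q$ is independent of $q\geq q_0$.
\end{lemma}

\begin{proof}
By linearity, assume $\varphi(x)=\min(x,c/q_0)$ with $1\leq c\leq q_0$. Since $\dim J_a/T^bJ_a=\min(a,b)$, we get $\langle H,\varphi\rangle_q=1-\rho_q(H^{cq/q_0})=1-\rho_{q_0}(H^c)$.
\end{proof}

For $q>1$, let $\pi_q(H)=q\rho_q(H^{q-1})$. This is the proportion of the dimension of $V_q(H)$ occupied by the blocks $J_q$, and $s(H)=\lim_q\pi_q(H)$.

\begin{lemma}\label{lem:K}
Let $r>1$ be a power of $p$, and let $K=y^r+H$, where $y$ is a new variable. Then $\pi_q(K)=\pi_r(H)$ for all $q\geq r$.
\end{lemma}

\begin{proof}
Put $N=H^{q-q/r}V_q(H)$. It is killed by $H^{q/r}$, and $\dim N=\rho_r(H^{r-1})\dim V_q(H)$ by \eqref{eq:rho}. Modulo $y^q$ we have $K^{q-1}\equiv H^{q-q/r}K^{q/r-1}$. Hence the image of $K^{q-1}$ on $V_q(K)$ is $K^{q/r-1}\cdot N[y]/(y^q)$. On $N[y]$ we have $y^q=K^{q/r}$, so this image is isomorphic to $N[y]/(K)$, of dimension $r\dim N$. Now divide by $\dim V_q(K)/q=\dim V_q(H)$.
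\end{proof}

\section{A Hilbert--Kunz function that records $p$-adic digits}\label{sec:digits}

Let $\mathcal E$ be the set of sequences $\eps=(\eps_e)_{e\geq0}$ of zeros and ones such that $\eps_e=0$ unless $e$ is even and $e\geq4$. Given $\eps\in\mathcal E$, put $\gamma_e=1$ for odd $e\geq3$ and $\gamma_e=\eps_e$ for all other $e$. Let $\gamma=\sum_e\gamma_ep^e\in\ZZ_p$. In $k[[t]]$ define
\[
\lambda=1+t,\qquad
\mu=\lambda^{1+\gamma}=(1+t)\prod_{\gamma_e=1}(1+t^{p^e}),\qquad
\nu=\frac{\mu-\lambda}{\mu-1}.
\]
For $0\neq c\in\ZZ_p$ we have $\ord_t(\lambda^c-1)=p^{v_p(c)}$. Since $v_p(\gamma)=3$, it follows that $\ord_t(\mu-1)=1$ and $\ord_t\nu=p^3-1$, for every $\eps$. Set
\[
P(X,Y)=(X-Y)(X-\lambda Y)(X-\nu Y),\qquad
f_\eps=P(x_1x_2,y_1y_2)\in k[[t,x_1,x_2,y_1,y_2]].
\]
We write $f_0$ for the series attached to the zero sequence.

\begin{proposition}\label{prop:digits}
For all $\eps\in\mathcal E$ and $e\geq1$,
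\[
\rho_{p^e}(f_\eps)=\rho_{p^e}(f_0)+4\eps_e\,p^{-5e}.
\]
\end{proposition}

\begin{proof}
Fix $q=p^e$. In this proof, ``constant'' means independent of $\eps$. We must show that the colength $L$ of $(\m^{[q]},f_\eps)$ equals a constant minus $4\gamma_e$.

\emph{Step 1: reduction to one sequence in $k[[t]]$.}
Let $O=k[t]/(t^q)$. The monomial basis shows that $V_q(x_1x_2)=\bigoplus_{a=1}^qJ_a^{\,\omega_a}$, where $\omega_a=2$ for $a<q$ and $\omega_q=1$. Therefore
\[
L=\sum_{a,b=1}^q\omega_a\omega_b\dim O[X,Y]/(P,X^a,Y^b).
\]
Grade each quotient by degree in $X,Y$. The components of degrees $0$ and $1$ do not involve $P$. Let $E=O[X]/(P(X,1))$. For $n\geq2$, setting $Y=1$ identifies the component of degree $n$ with the quotient of $E$ by the $O$-span of
\[
X^a,\dots,X^{a+i-1}\quad\text{and}\quad 1,\dots,X^{j-1},
\qquad\text{where } i=(n-a+1)_+,\quad j=(n-b+1)_+.
\]
The elements $1,X,X^2$ form an $O$-basis of $E$. So do $1,X^a,X^{a+1}$. Indeed,
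\[
E/tE=k[X]/(X)\times k[X]/(X-1)^2,
\]
and $X^a,X^{a+1}$ vanish in the first factor and form a basis of the second. The component of degree $n$ is therefore:
\begin{itemize}
\item zero, if $j\geq3$, or if $j\geq1$ and $i\geq2$;
\item free over $O$ of rank $3-i-j$, if $j\leq1$ and $i\leq2$, or if $(i,j)=(0,2)$;
\item $E/X^aE\cong O/(\nu^a)$, if $j=0$ and $i\geq3$;
\item $O/(u_a)$, if $(i,j)=(1,2)$, where $u_a\in k[[t]]$ is the coefficient of $X^2$ in the remainder of $X^a$ modulo $P(X,1)$.
\end{itemize}
These cases are exhaustive. In the third we used that $X-1$ and $X-\lambda$ are units modulo $X^a$. In the first three cases the dimension is constant. The last case means $n=a=b+1$. Hence
\begin{equation}\label{eq:L}
L=\text{constant}+\sum_{b=1}^{q-1}\omega_{b+1}\omega_b\min(q,\ord_tu_{b+1}).
\end{equation}

\emph{Step 2: the order of $u_{b+1}$.}
Lagrange interpolation gives
\[
u_a=\frac1{(1-\lambda)(1-\nu)}+\frac{\lambda^a}{(\lambda-1)(\lambda-\nu)}+\frac{\nu^a}{(1-\nu)(\lambda-\nu)}.
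\]
We have $1-\nu=t/(\mu-1)$ and $\lambda-\nu=\mu(1-\nu)$. Thus
\[
t(\lambda-\nu)u_{b+1}=(\lambda^{b+1}-\mu)+(\mu-1)\nu^{b+1}.
\]
Let $b\geq1$ and $v=v_p(b-\gamma)$, which is finite because $\gamma$ is not a nonnegative integer. The first term on the right has order $p^v$. The second has order $1+(b+1)(p^3-1)$, which exceeds both $p^3$ and $p^2b$.

If $v\geq4$, one of $v-1,v-2$ is odd and at least $3$. The corresponding digit of $b$ is then $1$, so $p^v\leq p^2b$. If $v\leq3$, then $p^v\leq p^3$. In both cases the first term has strictly smaller order. Since $\lambda-\nu$ is a unit,
\[
\ord_tu_{b+1}=p^{v_p(b-\gamma)}-1.
\]

\emph{Step 3: summation.}
Put $c(b)=\min(q,p^{v_p(b-\gamma)}-1)$. Then $c(q-1)=0$, and $c(0)$ is constant. So \eqref{eq:L} becomes
\[
L=\text{constant}+4\sum_{b=0}^{q-1}c(b).
\]
Here $b-\gamma$ runs through all residue classes modulo $q$. On a nonzero class, $c(b)$ depends only on the class, so these terms have constant sum. For the one remaining value of $b$ we have $\gamma-b=\sum_{i\geq e}\gamma_ip^i$. Thus $c(b)=q-1$ if $\gamma_e=1$, and $c(b)=q$ if $\gamma_e=0$. This proves the proposition.
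\end{proof}

\section{From Hilbert--Kunz functions to multiplicities}\label{sec:transfer}

For $n\geq0$ define the integers
\[
a_n=\frac{p^{n+1}-(-1)^np}{p+1},\qquad
a_n'=\frac{p^{n+1}+(-1)^n}{p+1},\qquad
\kappa_n=\frac{p-1}{p+1}\bigl(p^n-(-1)^n\bigr).
\]
Then $a_0=0$, $a_0'=1$, and $0\leq a_n,a_n'\leq p^n$. For $n\geq1$,
\[
a_n=p^n-a_{n-1},\qquad a_n'=p^n-a_{n-1}',\qquad \kappa_n=p^n-a_{n-1}-a_{n-1}'>0.
\]
For a module $N$, put
\[
\Phi_N(a,a')=\dim N[w]/\bigl((w+T)^a,w^{a'}\bigr).
\]
The next lemma iterates a standard reflection identity for Jordan blocks (compare \cite{HM93}). The choice of exponents is suggested by Dade's endo-permutation modules for cyclic $p$-groups \cite{Dade}.

\begin{lemma}\label{lem:reflection}
For every module $N$ and every $n\geq0$,
\[
\Phi_N(a_n,a_n')=\sum_{i=1}^n\kappa_i\dim N/T^{p^i}N.
\]
\end{lemma}

\begin{proof}
Both sides vanish for $n=0$. Let $n\geq1$, $q=p^n$, $a=a_{n-1}$ and $a'=a_{n-1}'$. By induction, it suffices to prove
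\begin{equation}\label{eq:reflection}
\Phi_N(q-a,q-a')=\Phi_N(a,a')+(q-a-a')\dim N/T^qN.
\end{equation}
Both ideals that occur contain $T^q=(w+T)^q-w^q$, so we may assume $T^qN=0$. Put
\[
\Lambda=N[w]/(w^q)=N[w]/((w+T)^q).
\]
We compute the rank of $(w+T)^{q-a}w^{a'}$ on $\Lambda$ in two ways. Since $(w+T)^{q-a}\Lambda\cong N[w]/((w+T)^a)$, the rank is $a\dim N-\Phi_N(a,a')$. Since $w^{a'}\Lambda\cong N[w]/(w^{q-a'})$, it is also $(q-a')\dim N-\Phi_N(q-a,q-a')$. This proves \eqref{eq:reflection}.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $f\in\m$, and let $x,y,w$ be new variables.
\begin{enumerate}
\item Formula \eqref{eq:series} holds. That is,
\[
\ehk(f+x^{p+1}-y^{p+1})=(p^2-1)\sum_{e\geq1}p^{-e}\bigl(1-\rho_{p^e}(f)\bigr).
\]
\item Let $g=w(w+f)^p$. If $q=p^n$ with $n\geq2$ even, then
\[
\rho_q\bigl(g^{(q-1)/(p+1)}\bigr)=\frac1q\Bigl(1+\sum_{e=1}^{n-1}\kappa_{n-e}\,\rho_{p^e}(f)\Bigr).
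\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q=p^n$ with $n\geq2$ even, $b=(q-1)/(p+1)$, and $N=V_q(f)$. By \eqref{eq:rho},
\[
\dim T^{p^i}N=\rho_{p^{n-i}}(f)\dim N\qquad(0\leq i\leq n).
\]

(1) The module $V_q(x^{p+1})$ has $p+1$ blocks, each of size $b$ or $b+1$. So the colength of $f+x^{p+1}-y^{p+1}$ at level $q$ is a sum of $(p+1)^2$ terms $\Phi_N(a,a')$ with $a,a'\in\{b,b+1\}$. Changing $a$ or $a'$ by one changes $\Phi_N(a,a')$ by at most $\dim N$. Since $(a_{n-1},a_{n-1}')=(b+1,b)$, Lemma~\ref{lem:reflection} shows that this colength, divided by $q\dim N$, is
\[
(p+1)^2\sum_{e=1}^{n-1}\frac{\kappa_{n-e}}{q}\bigl(1-\rho_{p^e}(f)\bigr)+O(1/q).
\]
Now $\kappa_{n-e}/q=\frac{p-1}{p+1}p^{-e}+O(1/q)$, uniformly in $e$. Let $n\to\infty$.

(2) We have $a_n=pb$ and $a_n'=pb+1=q-b$. The rank of $g^b=w^b(w+T)^{pb}$ on $N[w]/(w^q)$ equals the rank of $(w+T)^{a_n}$ on $N[w]/(w^{a_n'})$. This is $a_n'\dim N-\Phi_N(a_n,a_n')$. Lemma~\ref{lem:reflection} for the module $J_1$ gives $\sum_{i=1}^n\kappa_i=a_n=a_n'-1$. By the same lemma for $N$, the rank is therefore
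\[
\dim N+\sum_{i=1}^n\kappa_i\dim T^{p^i}N.
\]
The term $i=n$ is zero. Divide by $q\dim N$.
\end{proof}

For example, $p=2$ and $f=z^3$ in (1) give the known value $9/4$ for the Fermat cubic.

\begin{proof}[Proof of Theorem~\ref{thmC}]
The series $F_\eps=f_\eps+x^{p+1}-y^{p+1}$ has seven variables. Propositions~\ref{prop:digits} and~\ref{prop:transfer}(1) give
\[
\ehk(F_\eps)=\ehk(F_0)-4(p^2-1)\sum_{i\geq2}\eps_{2i}\,p^{-12i}.
\]
Multiply $p^{12}-1$ such series, in the same seven variables and with independently chosen sequences $\eps$. By (F2), we obtain all the numbers
\[
(p^{12}-1)\ehk(F_0)-4(p^2-1)\sum_{i\geq2}c_i\,p^{-12i},\qquad c_i\in\{0,\dots,p^{12}-1\}.
\]
They fill an interval $[a,b]$ with $0<a<b$. By (F2) again, every number in $\bigcup_{n\geq1}[na,nb]$ occurs in seven variables. This union contains a half-line.
\end{proof}

\section{The hypersurfaces $z^r-hz+H$}\label{sec:AS}

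Fix a power $r>1$ of $p$, and put $\theta_j=(r^j-1)/(r-1)$. Define functions $[0,1]\to[0,1]$ by
\[
\chi(x)=\min(rx,1),\qquad
\tau(x)=(1-|rx-1|)_+,\qquad
\psi_0(x)=(x-1/r)_+,\qquad
\psi_j=\psi_{j-1}\circ\tau.
\]
The function $\chi$ has level $r$. By induction, $\psi_j$ has level $r^{j+1}$. Note that $\tau-\frac1r\chi\circ\tau=\psi_1$.

Let $G=z^r-Tz$. For a module $N$, write $L_q(N,a)=\dim N[z]/(z^q,G^a)$.

\begin{lemma}\label{lem:AS}
Let $q=r^n$, and let $N$ be a module killed by $T^{\theta_n+1}$. For $1\leq j\leq n$, put $N_j=T^{q/r+\dots+q/r^j}N$. Then, for every integer $0\leq a\leq q$,
\[
\frac{L_q(N,a)}{q}=\chi(a/q)\dim N-\sum_{j=1}^nr^{1-j}\psi_j(a/q)\dim N_j.
\]
\end{lemma}

\begin{proof}
For $n=0$, both sides equal $a\dim N$. Let $n\geq1$, and put
\[
q'=q/r,\qquad x=a/q,\qquad a'=q'\tau(x)=(q'-|a-q'|)_+.
\]
The module $N_1=T^{q'}N$ is killed by $T^{\theta_{n-1}+1}$, because $\theta_n-q'=\theta_{n-1}$. Since $\theta_{n-1}+1\leq q'$, it is also killed by $T^{q'}$. We claim that
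\begin{equation}\label{eq:ASrec}
L_q(N,a)=q\chi(x)\dim N-\bigl(ra'\dim N_1-L_{q'}(N_1,a')\bigr).
\end{equation}
The expression in parentheses is the rank of $z^{q'}$ on $N_1[z]/(G^{a'})$. To prove the claim we use the identity
\[
G^{q'}=z^q-T^{q'}z^{q'}.
\]

Suppose $a\leq q'$, so that $a'=a$. The module $N[z]/(G^a)$ has dimension $ra\dim N=q\chi(x)\dim N$. On it, $z^q$ acts as $T^{q'}z^{q'}$, with image $z^{q'}\cdot N_1[z]/(G^a)$. This gives \eqref{eq:ASrec}.

Suppose $a\geq q'$, so that $a'=(2q'-a)_+$. The module $N[z]/(z^q)$ has dimension $q\dim N=q\chi(x)\dim N$. On it, $G^a$ acts as $-T^{q'}z^{q'}G^{a-q'}$, with image $z^{q'}G^{a-q'}\cdot N_1[z]/(z^q)$. Since $T^{q'}N_1=0$, we have $N_1[z]/(z^q)=N_1[z]/(G^{q'})$. Hence
\[
G^{a-q'}\cdot N_1[z]/(z^q)\cong N_1[z]/(G^{a'}),
\]
which gives \eqref{eq:ASrec} again.

Divide \eqref{eq:ASrec} by $q$, and apply the induction hypothesis to $N_1$ and $q'$. We obtain
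\[
\frac{L_q(N,a)}q=\chi(x)\dim N-\Bigl(\tau(x)-\frac{\chi(\tau(x))}r\Bigr)\dim N_1
-\sum_{j=1}^{n-1}r^{-j}\psi_j(\tau(x))\dim N_{j+1}.
\]
This is the asserted formula.
\end{proof}

For $0\neq H\in\m$, define
\begin{equation}\label{eq:CW}
C(H)=\langle H,\chi\rangle_r=\langle H,1\rangle_r=r(1-\rho_r(H)),
\qquad
W_j(H)=r^{1-j}\langle H,\psi_j\rangle_{r^{j+1}}.
\end{equation}
Lemma~\ref{lem:stable} and (F1) give $0\leq W_j(H)\leq r^{1-j}\ehk(H)$.

\begin{proposition}\label{prop:AS}
Let $h$ and $H\neq0$ be power series without constant term in disjoint variables, and let $z$ be a new variable. Suppose that $h^{\theta_j+1}\in\m^{[r^j]}$ for all $j\geq1$. Then
\[
\ehk(z^r-hz+H)=C(H)-\sum_{j\geq1}W_j(H)\,\rho_{r^j}(h^{\theta_j}),
\qquad
s(z^r-hz+H)\geq\pi_r(H).
\]
\end{proposition}

\begin{proof}
Write $F=z^r-hz+H$, and let $q=r^n$ with $n\geq1$. Lemma~\ref{lem:AS} applies to $N=V_q(h)$. Since $q/r+\dots+q/r^j=\theta_jq/r^j$, formula \eqref{eq:rho} gives $\dim N_j=\rho_{r^j}(h^{\theta_j})\dim N$. By \eqref{eq:coker}, the colength of $F$ at level $q$ is $\sum_an_a(H,q)L_q(N,a)$. Therefore
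\[
q(1-\rho_q(F))=\langle H,\chi\rangle_q-\sum_{j=1}^nr^{1-j}\langle H,\psi_j\rangle_q\,\rho_{r^j}(h^{\theta_j}).
\]
By Lemma~\ref{lem:stable}, $\langle H,\chi\rangle_q=C(H)$, and $r^{1-j}\langle H,\psi_j\rangle_q=W_j(H)$ for $j<n$. The term $j=n$ lies between $0$ and $r^{1-n}\langle H,1\rangle_q$, so it tends to zero. This proves the first assertion.

For the second, regard multiplication by $F^{q-1}$ on $V_q(F)$ as an endomorphism of a free module over the Artinian local ring $N$. Modulo the maximal ideal of $N$, it is multiplication by $(z^r+H)^{q-1}$ on $V_q(z^r+H)$. If this reduction has rank $c$, then the original matrix has an invertible $c\times c$ minor. Its rank over $k$ is then at least $c\dim N$. Hence $\pi_q(F)\geq\pi_q(z^r+H)=\pi_r(H)$, by Lemma~\ref{lem:K}.
\end{proof}

For example, take $r=2$, $h=x$ and $H=uv$. Then $C(H)=3/2$, $W_j(H)=2^{-j-1}$ and $\rho_{2^j}(h^{\theta_j})=2^{-j}$. We recover the value $4/3$ for the three-dimensional quadric cone.

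\section{Sums of monomials}\label{sec:monomials}

We keep $r$ fixed. We write $H\boxplus H'$ for a sum in disjoint sets of variables, and $H^{\boxplus n}$ for such a sum of $n$ copies of $H$. For $D\geq2$ let $M_D=x_1\cdots x_D$. A \emph{monomial sum} is a polynomial $M_{D_1}\boxplus\dots\boxplus M_{D_n}$ with $n\geq1$ and all $D_i\geq2$.

The blocks of $V_q(M_D)$ are generated by the monomials not divisible by $M_D$. Hence, for $1\leq a\leq q$,
\begin{equation}\label{eq:na}
n_a(M_D,q)=\#\{c\in\ZZ^D:\ \min\nolimits_ic_i=0,\ \max\nolimits_ic_i=q-a\}.
\end{equation}
This number is positive. It is nondecreasing in $D$, as one sees by appending a zero. It is also nondecreasing in $q$: it equals $1$ when $q-a=0$, and when $q-a>0$, raising all maximal entries is an injection.

By \eqref{eq:na}, $n_1(M_D,q)\geq q^D-2(q-1)^D$. Put
\[
\eta_D=2(1-r^{-2})^D.
\]
Then, for $p\leq q\leq r^2$, the module $V_q(H\boxplus M_D)$ is a direct sum of copies of $V_q(H)$ and a complement, and the complement occupies a proportion at most $\eta_D$ of the dimension. It follows that, for such $q$ and every $\varphi\geq0$,
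\begin{equation}\label{eq:small}
\langle H\boxplus M_D,\varphi\rangle_q\geq(1-\eta_D)\langle H,\varphi\rangle_q,
\qquad
\pi_q(H\boxplus M_D)\leq\pi_q(H)+\eta_D.
\end{equation}

\begin{lemma}\label{lem:monomial}
Let $H$ be a monomial sum in $d$ variables, and let $q>1$.
\begin{enumerate}
\item $\pi_q(H)>0$, $W_1(H)>0$, and $W_{j+1}(H)\geq r^{-d}W_j(H)$ for all $j\geq1$.
\item For fixed $D$, both $\pi_q(H\boxplus M_D^{\boxplus n})$ and $C(H\boxplus M_D^{\boxplus n})$ tend to $1$ as $n\to\infty$.
\item As $H'$ runs through all monomial sums, the numbers $\pi_p(H')$ are dense in $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each tensor factor of $V_q(H)$ contains all the blocks $J_1,\dots,J_q$. Since $J_1$ is the unit for the tensor product, so does $V_q(H)$. Thus $\pi_q(H)>0$. Since $\psi_1(1/r)>0$, also $W_1(H)>0$.

For $q\leq q'$, the module $V_q(M_D)$ is isomorphic to a direct summand of $V_{q'}(M_D)$, by the monotonicity of \eqref{eq:na}. Taking tensor products gives $n_a(H,q)\leq n_a(H,q')$. Moreover, $\psi_{j+1}(a/r^{j+2})=\psi_j(a/r^{j+1})$ for $a\leq r^{j+1}$. Hence the sum in
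\[
W_j(H)=r^{2-d(j+1)}\sum_{a=1}^{r^{j+1}}n_a(H,r^{j+1})\,\psi_j(a/r^{j+1})
\]
is nondecreasing in $j$. This gives the last inequality.

(2) If $T^qN=0$, then $N\otimes J_q$ is killed by $T^q$ and has dimension $q\dim N$. By \eqref{eq:coker} it has $\dim N$ blocks, so all of them are $J_q$. Therefore
\[
1-\pi_q(H\boxplus M_D^{\boxplus n})\leq(1-\pi_q(M_D))^n\longrightarrow0.
\]
The number $C$ is $r$ times the number of blocks of $V_r$, divided by $\dim V_r$. So $1\leq C\leq\pi_r+r(1-\pi_r)$, and the assertion about $C$ follows.

(3) The sequence $\pi_p(M_D^{\boxplus n})$, $n\geq1$, starts at a value at most $\eta_D$. It increases by at most $\eta_D$ at each step by \eqref{eq:small}, and it tends to $1$ by (2). Finally, $\eta_D\to0$ as $D\to\infty$.
\end{proof}

We will need to approximate a target by $C(H)$, with an error that is small compared with $W_1(H)$.

\begin{lemma}\label{lem:greedy}
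Let $D_0\geq2$ and $1<\alpha<C(M_{D_0})$. There is a monomial sum $H$ of order $D_0$ such that
\[
0<C(H)-\alpha\leq r^{-2}W_1(H).
\]
\end{lemma}

\begin{proof}
Put $\delta_D(H)=C(H)-C(H\boxplus M_D)$. By \eqref{eq:coker}, $J_a\otimes J_c$ has $\min(a,c)$ blocks. Since $\sum_aa\,n_a(M_D,r)=r^D$, this gives
\[
\delta_D(H)=\langle H,\varphi_D\rangle_r,\qquad
\varphi_D(x)=r^{-D}\sum_{a=1}^rn_a(M_D,r)\,(a-rx)_+\geq0.
\]
The monotonicity of \eqref{eq:na} in $D$ gives $\varphi_{D+1}\geq\varphi_D/r$. Together with \eqref{eq:small} and $C(H)\leq r$, we obtain
\begin{equation}\label{eq:delta}
0\leq\delta_D(H)\leq r\eta_D,\qquad
\delta_{D+1}(H)\geq\frac{\delta_D(H)}r,\qquad
\delta_D(H\boxplus M_D)\geq(1-\eta_D)\delta_D(H).
\end{equation}

Start with $H_{D_0-1}=M_{D_0}$. For $D\geq D_0$, let $H_D=H_{D-1}\boxplus M_D^{\boxplus m_D}$, where $m_D\geq0$ is the largest integer for which $C(H_D)>\alpha$. This integer exists by Lemma~\ref{lem:monomial}(2). Every $H_D$ has order $D_0$. By maximality,
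\begin{equation}\label{eq:error}
0<C(H_D)-\alpha\leq\delta_D(H_D)\leq r\eta_D\longrightarrow0.
\end{equation}
It remains to bound $W_1(H_D)$ away from zero.

Choose $D_1\geq D_0$ with $\eta_{D_1}\leq1/(4r)$, and let $D\geq D_1$. Then $(1-\eta_{D+1})^i\geq1/2$ for $0\leq i\leq2r$. By \eqref{eq:delta} and \eqref{eq:error}, adding $2r$ copies of $M_{D+1}$ to $H_D$ lowers $C$ by
\[
\sum_{i=0}^{2r-1}\delta_{D+1}\bigl(H_D\boxplus M_{D+1}^{\boxplus i}\bigr)
\geq r\,\delta_{D+1}(H_D)\geq\delta_D(H_D)\geq C(H_D)-\alpha.
\]
Adding further copies cannot increase $C$, so $m_{D+1}<2r$. Now \eqref{eq:small}, with $q=r^2$ and $\varphi=\psi_1$, gives
\[
W_1(H_D)\geq W_1(H_{D_1})\prod_{i>D_1}(1-\eta_i)^{2r}\qquad(D\geq D_1).
\]
The right side is a positive constant, since $\sum_i\eta_i<\infty$. By \eqref{eq:error}, we may take $H=H_D$ for $D$ large.
\end{proof}

\section{Proofs of Theorems~\ref{thmB} and~\ref{thmD}}\label{sec:proof}

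From now on $r=p^\ell$ with $\ell\geq2$ even, so that $p+1$ divides $r-1$. Let $H$ be a monomial sum in $d$ variables, and write $W_j=W_j(H)$. Put
\[
B=\sum_{j\geq1}W_jr^{-2j},\qquad
B_e=\sum_{j>e/\ell}W_jr^{-2j}\kappa_{\ell j-e}\quad(e\geq1).
\]
Since $\sum_{i=1}^{\ell j}\kappa_i=a_{\ell j}\leq r^j$, the series $\sum_eB_e$ converges. Lemma~\ref{lem:monomial}(1) and the substitution $j\mapsto j+1$ give
\begin{equation}\label{eq:Be}
B\geq r^{-2}W_1>0,\qquad B_e>0,\qquad B_{e+\ell}\geq r^{-d-2}B_e.
\end{equation}
For a power series $f$ without constant term, define
\[
S_H(f)=B+\sum_{e\geq1}B_e\,\rho_{p^e}(f).
\]

\begin{proposition}\label{prop:master}
Let $K$ be a power series without constant term such that $\pi_q(K)$ has the same value $\sigma$ for all $q\geq p$. Take the variables of $f$, $K$ and $H$ to be disjoint, and let $w,z$ be new variables. Then
\begin{equation}\label{eq:F}
F=z^r-\bigl(w(w+f)^p\bigr)^{(r-1)/(p+1)}K^{r-1}z+H
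\end{equation}
defines a strongly $F$-regular hypersurface, and
\[
\ehk(F)=C(H)-\sigma S_H(f).
\]
\end{proposition}

\begin{proof}
Let $g=w(w+f)^p$ and $h=g^{(r-1)/(p+1)}K^{r-1}$. For $q=r^j$ we have
\[
h^{\theta_j}=g^{(q-1)/(p+1)}K^{q-1}.
\]
In particular, $h^{\theta_j+1}$ is divisible by $K^q$, so Proposition~\ref{prop:AS} applies. By \eqref{eq:rho} and Proposition~\ref{prop:transfer}(2),
\[
\rho_{r^j}(h^{\theta_j})=\sigma r^{-2j}\Bigl(1+\sum_{e=1}^{\ell j-1}\kappa_{\ell j-e}\,\rho_{p^e}(f)\Bigr).
\]
Substitute this into Proposition~\ref{prop:AS} and interchange the two sums, whose terms are nonnegative. This gives the formula for $\ehk(F)$. Finally, $s(F)\geq\pi_r(H)>0$, so (F3) applies.
\end{proof}

\begin{proposition}\label{prop:interval}
Let $m=2r^{d+7}$. There are real numbers $S_1>S_0\geq B$ such that every number in $[S_0,S_1]$ equals $S_H(f)$ for some power series $f$ in $5m$ variables.
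\end{proposition}

\begin{proof}
Put $\beta_i=\rho_{r^i}(f_0)$. By (F1), $\beta_i\to1$. Choose $i_0\geq2$ such that $\beta_i^m\geq1/2$ for all $i\geq i_0$.

Let integers $c_i\in\{0,\dots,m\}$ be given for $i\geq i_0$. Choose $m$ sequences in $\mathcal E$ so that exactly $c_i$ of them have a $1$ in position $\ell i$, and all other entries are zero. Let $f$ be the product of the corresponding $m$ series $f_\eps$, in disjoint sets of variables. By \eqref{eq:rho} and Proposition~\ref{prop:digits},
\[
S_H(f)=S_0+\sum_{i\geq i_0}Z_i(c_i),\qquad
Z_i(c)=B_{\ell i}\Bigl(\beta_i^{m-c}(\beta_i+4r^{-5i})^c-\beta_i^m\Bigr),
\]
where $S_0\geq B$ is the value obtained when all $c_i$ are zero.

Put $\Delta_i=4r^{-5i}B_{\ell i}$, which tends to zero. The number $\beta_i+4r^{-5i}$ is a normalized rank, so it is at most $1$. Therefore
\[
Z_i(0)=0,\qquad \tfrac12\Delta_i\leq Z_i(c+1)-Z_i(c)\leq\Delta_i\quad(0\leq c<m).
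\]
By \eqref{eq:Be}, $\Delta_{i+1}\geq r^{-d-7}\Delta_i$. Our choice of $m$ now gives
\[
Z_{i+1}(m)\geq\tfrac12m\Delta_{i+1}\geq\Delta_i.
\]

Given $\xi\in[0,Z_i(m)]$, let $c_i\leq m$ be largest with $Z_i(c_i)\leq\xi$. The remainder $\xi-Z_i(c_i)$ lies in $[0,\Delta_i]\subseteq[0,Z_{i+1}(m)]$, so the step can be repeated with $i+1$. Starting at $i=i_0$, the remainders tend to zero. Thus every $\xi\in[0,Z_{i_0}(m)]$ has the form $\sum_iZ_i(c_i)$. Take $S_1=S_0+Z_{i_0}(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $1<\alpha<D$. We make the following choices in order.

First choose an even power $r>D$ of $p$ so large that
\[
C(M_D)=r\bigl(1-(1-1/r)^D\bigr)>\alpha.
\]
This is possible because the left side tends to $D$ as $r\to\infty$.

Next, by Lemma~\ref{lem:greedy}, choose a monomial sum $H$ of order $D$ with $0<C(H)-\alpha\leq r^{-2}W_1(H)$. Let $S_0<S_1$ be given by Proposition~\ref{prop:interval} for this $H$. By \eqref{eq:Be}, $C(H)-\alpha\leq S_0$.

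By Lemma~\ref{lem:monomial}(3), there is therefore a monomial sum $H'$ such that $\sigma=\pi_p(H')$ satisfies
\[
\frac{C(H)-\alpha}{S_1}<\sigma<\frac{C(H)-\alpha}{S_0}.
\]
Put $K=y^p+H'$. By Lemma~\ref{lem:K}, $\pi_q(K)=\sigma$ for all $q\geq p$.

Now let $f$ vary as in Proposition~\ref{prop:interval}. By Proposition~\ref{prop:master}, the series $F$ in \eqref{eq:F} define strongly $F$-regular hypersurfaces, in a fixed number of variables. Their Hilbert--Kunz multiplicities cover the interval
\[
\bigl[\,C(H)-\sigma S_1,\ C(H)-\sigma S_0\,\bigr],
\]
which contains $\alpha$ in its interior. Since $F-H$ has order at least $r>D$, each $F$ has order $D$. If $D=2$, then $H$ contains a monomial $uv$ whose variables occur nowhere else in $F$, so $s(F)=2-\ehk(F)$ by (F4).

Finitely many such intervals cover the compact interval $I$. Adding unused variables changes neither invariant, so one value of $n$ serves for all of $I$.
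\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Replace $f$ by a polynomial congruent to it modulo $\m^{[p^N]}$. This does not change $\rho_{p^e}(f)$ for $e\leq N$. Hence it changes $S_H(f)$ by at most $\sum_{e>N}B_e$, which tends to zero as $N\to\infty$. Since $H$ and $K$ are polynomials, the new series \eqref{eq:F} is a polynomial. It has the same order, and Proposition~\ref{prop:master} still applies, as does (F4) when $D=2$. This proves (1).

For (2), take $r=p^2$, $H=uv$, $K=y$ and $f=f_\eps$ in \eqref{eq:F}. Then $\sigma=1$, and $F$ has ten variables. By (F4) and Propositions~\ref{prop:master} and~\ref{prop:digits},
\[
s(F)=2-C(uv)+S_H(f_0)+4\sum_e\eps_eB_e\,p^{-5e}.
\]
The subsums of a convergent infinite series of positive terms form an uncountable set. By the truncation argument above, the set $\Sigma$ of $F$-signatures of polynomials in ten variables therefore has uncountable closure.

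Suppose that $\Sigma$ contained no infinite strictly increasing sequence. Then neither would its closure. Every point of the closure would be the right endpoint of an open interval disjoint from the closure, so the closure would be countable. This is a contradiction. The same argument applies to decreasing sequences.
\end{proof}

\end{document}
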